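# Exact simplicial volumes of hyperbolic 3-manifolds with geodesic boundary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the simplicial volume exactly for infinitely many commensurability classes of compact hyperbolic 3-manifolds with nonempty geodesic boundary. To our knowledge, no value was previously known. We also show that the manifolds of least volume with boundary of genus $g$ have simplicial volume $22g/3+O(1)$, and that $\|M\|\ge\frac74\|\partial M\|$ for every compact hyperbolic 3-manifold with geodesic boundary.

## 1. Introduction

The simplicial volume $\|M\|$ of a compact oriented manifold is the $\ell^1$-seminorm of its real relative fundamental class. It is multiplicative under finite covers, which extends it to nonorientable manifolds. For closed or cusped hyperbolic 3-manifolds, Gromov and Thurston proved that $\|M\|=\operatorname{vol}(M)/v_3$, where $v_3$ is the volume of the regular ideal tetrahedron [G, T].

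From now on, $M$ is a compact hyperbolic 3-manifold with nonempty geodesic boundary, so $\|\partial M\|=2|\chi(\partial M)|$. Let $\mathcal M_g$ be the set of such manifolds having an ideal triangulation with $g$ tetrahedra and one edge. They have the least volume among those with connected boundary of Euler characteristic $2-2g$ [Mi]. The best previous results are as follows.

- Jungreis [J] proved that $\|M\|>\operatorname{vol}(M)/v_3$. Frigerio and Pagliantini [FP] showed that the ratio of the two sides can approach 1.
- Bucher, Frigerio and Pagliantini proved that $\|M\|\ge\frac54\|\partial M\|$ [BFP1], and a further bound involving volume [BFP2]. On $\mathcal M_g$ these give the lower bounds $6.461$, $10.882$, $15.165$ for $g=2,3,4$, and $5g-5$ for $g\ge5$.
- Frigerio and Moraschini proved an extremal property of regular truncated tetrahedra [FM1]. They used it to compute a different invariant, the *ideal* simplicial volume, on $\mathcal M_g$ [FM2].

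As [BFP2], [FM2] and [F] all point out, $\|M\|$ itself was not known for any $M$.

In Section 4 we glue $3N-11$ truncated tetrahedra into an explicit hyperbolic orbifold $O_{N,k}$ with geodesic boundary. A manifold cover of it has an ideal triangulation with $e_L$ *low* edges, of valence $N$, and $e_H$ *high* edges, of valence at least $k$.

**Theorem A.** *Let $N$ be even and sufficiently large, and let $k$ be even and sufficiently large in terms of $N$. Every manifold $M$ covering $O_{N,k}$ with finite degree $m$ satisfies*
$$\|M\|=\tfrac{11}{6}\|\partial M\|+\tfrac53e_L+\tfrac73e_H=(22N-92)\,m-5e_H .$$

The commensurability invariant $\|M\|/\|\partial M\|$ exceeds $11/6$ on these manifolds and tends to $11/6$ as $N\to\infty$. So they form infinitely many commensurability classes.

**Theorem B.** *There are constants $N_0$ and $C$ with the following properties. If $M$ has an ideal triangulation with $e$ edges, all of valence at least $N_0$, then*
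$$\|M\|\ge\tfrac{11}6\|\partial M\|+\tfrac53e .$$
*If $M\in\mathcal M_g$ and $6g\ge N_0$, then*
$$\tfrac{22}3g-\tfrac{17}3\le\|M\|\le\tfrac{22}3g+C .$$
*When $3$ divides $g$, one can replace $C$ by $-5$.*

**Theorem C.** *Every $M$ satisfies $\|M\|\ge\frac74\|\partial M\|$.*

By Theorem A, the optimal constant in Theorem C is at most $11/6$. We do not make the thresholds in Theorems A and B explicit.

The upper bounds come from explicit cycles in finite covers (Section 5). For the lower bounds we build a cochain from boundary area and sawtooth functions around the edges (Section 6). It gives the formula of Theorem A up to one error term (Section 7), which the combinatorics of $O_{N,k}$ absorbs (Section 8). Sorting simplices by how they meet the boundary is an idea from [BFP1, BFP2]. The use of cyclic order is inspired by Bucher's computation for products of surfaces [B].

## 2. Cycles, and the proof of Theorem C

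Passing to a double cover, assume that $M$ is oriented, and put $\Gamma=\pi_1M$ and $\chi=|\chi(\partial M)|$. The universal cover is a convex subset of $\mathbb H^3$. We call its oriented boundary components *planes* and their points *labels*. The labels $p,q,r$ lie in planes $P,Q,R$.

The *foot* of $Q$ in $P$ is the endpoint in $P$ of their common perpendicular. Three planes span a right-angled hexagon, and four span a truncated tetrahedron. Its truncation triangles are spanned by feet, and their angles are its dihedral angles. It may be flat, with two opposite angles $\pi$ and the others $0$. We write $S\le2\pi$ for the sum of its dihedral angles.

A *cycle* is a $\Gamma$-invariant real alternating chain of quadruples of labels, with finitely many orbits, whose boundary consists of triples each lying in one plane. We discard quadruples lying in one plane. We orient the remaining simplices so that their coefficients are positive. **All global sums are taken modulo $\Gamma$.**

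Straightening and antisymmetrizing turn a cycle into a singular relative cycle. Conversely, one can lift a singular relative cycle and move its vertices equivariantly to the boundary, fixing those already there. Neither operation increases the norm. So $\|M\|$ is the infimum of $\|z\|$ over cycles $z$ representing the fundamental class.

A simplex has type 31, 22, 211 or 1111, according to how its labels are distributed among planes. Let $t_{31},t_{22},t_{211},t_{1111}$ be the total coefficients of the four types.

Choose any equivariant map $p\mapsto p^*$ preserving each plane. Project labels to $P$ by sending $p\in P$ to $p^*$, and $q\in Q\ne P$ to the foot of $Q$. Let $\omega_P(x,y,w)$ be the signed area of the projected triangle divided by $2\pi$. This is a cocycle with $|\omega_P|\le\frac12$. If an invariant alternating cochain $\beta$ equals $c\,\omega_P$ on each $P^3$, then every fundamental cycle satisfies
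$$\delta\beta(z)=\beta(\partial z)=c\chi. \tag{1}$$

Let $\beta_0$ be the sum of $\omega_P$ over the distinct planes $P$ meeting a triple. By the cocycle identity, $\delta\beta_0$ vanishes except on type 1111, where
$$\delta\beta_0(\sigma)=-\sum_j(-1)^j\omega_{P_j}(\partial_j\sigma)=\pm\,(2-S/\pi). \tag{2}$$
The four terms have the same sign, determined by the determinant of the four unit normals. We call $\sigma$ *positive* if $\delta\beta_0(\sigma)\ge0$.

The *front* of an ordered triple of planes $(P,Q,R)$ is the side of its hexagon on which $\omega_P(\cdot,q,r)>0$. It is invariant under cyclic permutations. A positive tetrahedron lies in front of each of its faces, taken with the boundary orientation. For flat tetrahedra this holds in the limiting sense.

*Proof of Theorem C.* Only simplices of type 31 have a face in a plane, so $t_{31}\ge2\chi$. By (1) and (2), $t_{1111}\ge\chi/2$.

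Let $\beta'$ equal $\omega_P$ on triples with at least two labels in $P$, and vanish on triples meeting three planes. Then $\delta\beta'$ vanishes except on type 211, where
$$\delta\beta'(p,p',q,r)=\omega_P(p,q,r)-\omega_P(p',q,r)\in[-1,1].$$
Hence $t_{211}\ge\chi$, and $\|z\|\ge\frac72\chi$. ∎

## 3. Triangulations of large valence

Write $\ell_{ij}$ and $\theta_{ij}$ for the edge lengths and dihedral angles of a truncated tetrahedron.

**Lemma 1.**

(a) *Let $v,w\in P$ be the feet of two planes at distances $\ell,\ell'$ from $P$. In any triangle in $P$ with side $vw$, the angles at $v$ and $w$ satisfy $\alpha_v\alpha_w\le\ell\ell'$.*

(b) *We have $\sin(\theta_{12}/2)\le\tanh(\ell_{12}/2)\cosh(\ell_{34}/2)$. The ratio of the two sides tends to 1 when the five lengths other than $\ell_{34}$ tend to 0.*

(c) *If $S<\pi$, then $\cosh\ell_{ij}\le\cos^{-4}(S/2)$.*

*Proof.* (a) Let $b$ be the length of $vw$. The hexagon cosine law gives $\cosh b\ge(\cosh\ell\cosh\ell'+1)/(\sinh\ell\sinh\ell')$. Comparing with a triangle whose third vertex is ideal, we get
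$$\tan\tfrac{\alpha_v}2\tan\tfrac{\alpha_w}2\le e^{-b}\le\tanh\tfrac\ell2\tanh\tfrac{\ell'}2 .$$

(b) Put $\ell=\ell_{12}$. For $i=3,4$, let the perpendicular from the edge $12$ to the plane $P_i$ have length $h_i$ and start at distance $s_i$ from $P_1$. Then
$$\sinh h_i\sinh s_i=\cosh\ell_{1i},\qquad \sinh h_i\sinh(\ell-s_i)=\cosh\ell_{2i},$$
$$\cosh\ell_{34}=\sinh h_3\sinh h_4\cosh(s_3-s_4)-\cosh h_3\cosh h_4\cos\theta_{12}.$$
Thus $\sinh h_i\ge1/\sinh(\ell/2)$, which gives $1-\cos\theta_{12}\le\tanh^2(\ell/2)(1+\cosh\ell_{34})$. In the stated limit, $s_i\sim\ell/2$ and $\sinh h_i\sim2/\ell$. So $\cosh h_3\cosh h_4(1-\cos\theta_{12})=1+\cosh\ell_{34}+o(1)$.

(c) Use the formula $\cosh\ell_{ij}=c_{ij}/\sqrt{d_id_j}$ of [FM1, §1]. There $c_{ij}\le2|\cos\theta_{ij}|+2+\sin^2\theta_{ij}\le4$. If $a,b,c$ are the angles at vertex $i$, then $d_i=4\prod\cos\frac{a\pm b\pm c}2\ge4\cos^4(S/2)$. ∎

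From now on, $o(1)$ denotes a quantity that tends to 0, uniformly in all other data, as the smallest valence tends to infinity.

**Lemma 2.** *Take a finite face pairing of tetrahedra and integers $k_e\ge1$ such that all the numbers $d_e=k_e\cdot\operatorname{valence}(e)$ are large. It is realized by truncated tetrahedra with angle sum $2\pi/k_e$ around each edge $e$. As $\min d_e\to\infty$, the length of $e$ and all angles at $e$ are $(1+o(1))2\pi/d_e$.*

*Proof.* Any six small lengths define a truncated tetrahedron, since the Gram matrix has signature $(3,1)$. By Lemma 1(b), $\theta_{ij}/\ell_{ij}\to1$. So the map
$$\ell_e\mapsto\ell_e\cdot\frac{2\pi/k_e}{\text{angle sum at }e}=(1+o(1))\frac{2\pi}{d_e}$$
preserves the box $\prod_e[\pi/d_e,4\pi/d_e]$. Apply Brouwer's theorem. ∎

For $k_e=1$, Feng, Ge and Hua [FGH] prove existence as soon as all valences are at least 10.

Let $T$ be a triangulation of $M$ of this kind, with $n$ tetrahedra and $e$ edges. Then $\|\partial M\|=4(n-e)$. Call a pair of planes, or their common perpendicular, *short* if an edge of the lift $\widetilde T$ joins them.

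**Lemma 3.** *If four planes do not span a tetrahedron of $\widetilde T$, then some pair of them is not short. The distance $\ell$ between such a pair satisfies $\cosh\ell\ge6$.*

*Proof.* Let $PQ$ be short, of length $\ell$, and let $R_j$ be the other planes of the tetrahedra around it. Suppose that $PR$ and $QR$ are short. Some $R_j$ makes an angle at most $(\frac12+o(1))\ell$ with $R$ around $PQ$, so Lemma 1(b) forces $R=R_j$. By the same lemma, $R_iR_j$ is short only if $R_i$ and $R_j$ are consecutive. This proves the first claim.

A common perpendicular that is not short leaves its first tetrahedron through the face opposite its starting plane. The same holds at its other end. These two segments do not overlap, since otherwise they would coincide and one tetrahedron would contain both ends. The tetrahedra converge to the regular ideal octahedron, whose opposite faces are at distance $\cosh^{-1}2$. So the length is at least $2\cosh^{-1}2-o(1)=\cosh^{-1}7-o(1)$. ∎

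The truncation triangles of $\widetilde T$ triangulate each plane. We call the edges of this triangulation *arcs*. Its vertices are the ends of the short edges.

## 4. The examples

**An annulus.** Let $N$ be even. Form a strip from the cyclically directed triangles
$$C_j:\ v_{j-1}\to v_j\to v_{j+1}\to v_{j-1},\qquad C'_j:\ v_{j-1}\to w_j\to v_{j+1}\to v_{j-1}\qquad(j\in\mathbb Z).$$
At each $v_j$, fill the gap between $v_jw_{j-1}$ and $v_jw_{j+1}$ with $N-5$ triangles, called *petals*. Since $N-5$ is odd, the directions extend so that all petals are cyclic. A petal has two *radial* edges, at $v_j$, and one *outer* edge.

Name the petals $X,Y,X,\dots,X$ in order when $j$ is even, and $Y,X,Y,\dots,Y$ when $j$ is odd. The quotient by $j\mapsto j+2$ is an annulus with $N-5$ petals of each name.

Cone off this annulus, and direct the new edges towards the apex. The two edges over the interior vertices have valence $N$. These are the *low* edges. All other edges will be *high*.

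**The gluing.** Glue the base $C_j$ to the base $C_j'$ by
$$(v_{j-1},v_j,v_{j+1})\mapsto(w_j,v_{j+1},v_{j-1}).$$
This preserves directions.

Match the $X$-petals with the $Y$-petals in any way. For each pair, add a *connector* tetrahedron, directed by $1\to2\to3\to4\to1$, $1\to3$ and $2\to4$. Glue it as follows. The *side* of a petal means the cone on its outer edge.

| Face | Glued to | Condition | Directions |
|---|---|---|---|
| 123 | side of $Y$ | $3\mapsto$ apex | only 12 is reversed |
| 234 | side of $X$ | $4\mapsto$ apex | only 23 is reversed |
| 124 | base of $Y$ | $24\mapsto$ outer edge | preserved |
| 134 | base of $X$ | $41\mapsto$ outer edge | preserved |

This pairs all the faces of $3N-11$ tetrahedra. Apply Lemma 2 with $k_e=1$ on low edges and $k_e=k$ on high edges. The result is the orbifold $O_{N,k}$. Since $k$ is even, an edge glued to itself in reverse has a rotary reflection of order $k$ as its holonomy. Selberg's lemma provides finite manifold covers $M$. A cover of degree $m$ has $n=(3N-11)m$ and $e_L=2m$.

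**Its combinatorics.** The truncation triangles at the apexes form annuli in $\partial M$. We call their lifts to the planes *strips*, and the interior vertices of strips *core vertices*. At each boundary vertex, a strip occupies a *sector* of two or three triangles. Strips are therefore locally convex, hence embedded and convex. The number of sectors in $\partial M$ is
$$L=2(N-5)m=\tfrac13(2n-4e_L). \tag{3}$$

**Lemma 4.** *Around a high edge, consecutive sectors are separated by at most 12 tetrahedra, and the direction of the edge reverses exactly once between them. In particular, sectors occur alternately at its two ends.*

*Proof.* Start at a radial edge of a petal, cross the base, and continue around the edge. The edges met before reaching a sector are:

- from an $X$-petal, either $13$ or $34$, with no reversal;
- from a $Y$-petal, either $(12,\ \text{outer edge of }Y,\ 24)$ or $(41,\ \text{outer edge of }X,\ 23)$, with one reversal.

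In the other direction, a radial edge either leads directly to a petal of the other name, or follows the sequence
$$v_{j-1}w_j\subset C'_j,\quad v_{j+1}v_{j-1}\subset C_j,C'_j,\quad v_jv_{j+1}\subset C_j,C_{j+1},\quad w_{j+1}v_{j+2}\subset C'_{j+1}.$$
This has six terms and no reversal. It joins end petals at $v_{j-1}$ and $v_{j+2}$, which have different names. These sequences account for all the edges that do not meet an apex. ∎

## 5. The upper bounds

Each corner of a boundary triangle is a *head* or a *tail* of a directed edge. A *run* is a maximal sequence of consecutive head corners around a vertex. By Lemma 4, each run at a high vertex contains exactly one sector.

A triangle outside the strips has one or two head corners. If it has two, the arc joining them lies on a strip. So following runs towards their sectors leads from each outside triangle to a well-defined triangle of a strip.

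Call an arc *free* if it is not interior to a run at either end. The annuli have $A+e_L$ interior arcs, where $A$ is their number of triangles, and none of these is free. Each outside triangle gives one more non-free arc, the first on its way to a strip. There are $6n$ arcs and $4n$ triangles, so the number $f$ of free arcs satisfies
$$f\le2n-e_L .$$

Cut each annulus along a path of boundedly many arcs. Give all triangles of each lifted piece one label in their plane, equivariantly. Give each outside triangle the label of the triangle it leads to. Labels then change only across free arcs and cuts. We first count as if there were no cuts.

Each tetrahedron of $T$ gives a positive simplex of type 1111. Across each face of $T$, change the three labels one at a time, using one simplex of type 211 for each free arc.

Around an edge $PQ$ there now remains a closed path of pairs $(p,q)$, in which each *move* changes one coordinate. The remaining boundary has one triangle for each move, namely $(p,p',q)$ or $-(q,q',p)$. We fill these paths using two operations:

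- merging two consecutive moves in the same coordinate costs one simplex of type 31;
- exchanging two consecutive moves in different coordinates costs one simplex of type 22.

Around a low edge, all moves are at the non-core end, where $N/2$ arcs are free. A path with $b\ge2$ such moves costs $b-2$ simplices.

Around a high edge, moves occur only at the tail end, except at a reversal, where both ends may move. At most one edge of any face reverses. So we can order the moves so that an edge with $2j$ sectors has at most $2j$ blocks of moves in the same coordinate.

A path with $b$ moves and $2j\ge4$ blocks is reduced to $2j$ moves by $b-2j$ merges. It is reduced to four moves by $3(j-2)$ further operations, and then bounds one simplex. The total is $b+j-5$. Paths with at most two blocks cost at most $b$, so the same bound holds for them, as $j\ge5$ here.

Each free arc gives two moves. By (3), the number of simplices is at most
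$$n+3f+\tfrac L2-5e_H-2e_L\le\tfrac{22}3n-\tfrac{17}3e_L-5e_H.$$
Evaluating $\delta\beta_0$ shows that the cycle is fundamental.

The cuts add boundedly many moves, and hence boundedly many simplices, per annulus. By residual finiteness, there are finite covers in which the number of annuli divided by the degree is arbitrarily small. Multiplicativity gives
$$\|M\|\le\tfrac{22}3n-\tfrac{17}3e_L-5e_H=\tfrac{11}6\|\partial M\|+\tfrac53e_L+\tfrac73e_H. \tag{4}$$

**The upper bound in Theorem B.** All members of $\mathcal M_g$ are glued from $g$ copies of the same regular tetrahedron. They cover a common reflection orbifold with equal degree, so it suffices to treat one of them.

Take the annulus made of the $C_j$ alone, modulo $j\mapsto j+2$. Regard $C_0$ as an $X$-petal and $C_1$ as a $Y$-petal, and add one connector. The result has one edge, of valence 18, which passes through the connector in the order $13,12,24,34,41,23$. The loop around this edge crosses the face 123 algebraically once. So the $j$-fold cyclic branched cover dual to that face lies in $\mathcal M_{3j}$. Lemma 4 and the count $L=2n/3$ hold for it, and the argument above gives $\|M\|\le\frac{22}3g-5$ for large $g=3j$.

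For other $g$, take a tetrahedron $abcd$ and glue $acd$ to $bcd$ by $(a,c,d)\mapsto(d,b,c)$. Identify its free faces by $(a,b,c)\mapsto(b,a,d)$. Going around the edges from one free face to the other then returns each edge to itself, reversed, and no edge class closes up inside. So inserting two such blocks in series at a face preserves the single edge. Inserting two or four blocks reaches all large $g$. This adds boundedly many moves per sheet to the construction, giving $\|M\|\le\frac{22}3g+C$.

## 6. A cochain for the lower bound

In Sections 6 and 7, $T$ is any triangulation of large valence, and its edges are divided arbitrarily into low and high ones. For an edge of valence $d$, and for its two ends, put
$$\kappa=\frac4{d-6}\ \text{ if it is low},\qquad\kappa=0\ \text{ if it is high}.$$

The *dial* of a short edge is the circle of directions around it, which is also the circle of directions at either end. Parametrize it by $\mathbb R/d\mathbb Z$, linearly on each tetrahedron, so that each tetrahedron occupies a unit *cell*.

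Fix a fundamental cycle $z$. For each label $p\in P$ occurring in $z$, choose equivariantly a vertex $o_p$ of $P$ far from the finitely many feet of planes occurring with $p$. Take $p^*$ close to $o_p$ and on no geodesic through two feet. We may assume that any two of these finitely many feet subtend an angle less than $1/100$ at $p^*$. All weights considered below vanish near $o_p$, so we ignore the vertices there.

### Windows

The *level* of a vertex is its combinatorial distance from $o_p$. We use the standard layer structure of a triangulated plane with all degrees at least 7. Combinatorial balls are discs, and each boundary vertex of a ball lies in two or three of its triangles. We call these the *inner* triangles at that vertex. The vertex has one or two *parents* on the previous level, respectively. Our angles are small, so balls are convex. In particular, the direction from a vertex to $p^*$ lies in an inner triangle.

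A triangle with one vertex $v$ on some level and two on the next is a *fan triangle* of $v$. The other triangles are *bridges*. Each bridge is the triangle $\tau^+$ across the outer arc of a unique fan triangle $\tau$. Around a vertex we see its inner triangles, a bridge, $d-4$ or $d-5$ fan triangles, and another bridge.

Let $\nu$ be the following probability measure on the fan triangles of $v$. It is uniform if $v$ is low. If $v$ is high, it is uniform on all but the first 40 and the last 40.

We assign to each vertex $w$ an interval $W_p(w)$ of length 3 in its dial, called its *window*. If $w$ has two parents, the window consists of the three inner cells. Otherwise $w$ is the common child of consecutive fan triangles $\tau_i,\tau_{i+1}$ of its parent. Put $y=\nu(\tau_1)+\dots+\nu(\tau_i)$. The window consists of these two cells, a fraction $1-y$ of $\tau_i^+$, and a fraction $y$ of $\tau_{i+1}^+$.

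Every window contains the direction of $p^*$. Let $g_p(v,\tau)$ be the length of the part of the cell $\tau$ outside $W_p(v)$. By construction, every fan triangle $\tau$ satisfies
$$\sum_{v\in\tau}g_p(v,\tau)=1,\qquad\sum_{v\in\tau^+}g_p(v,\tau^+)=1+\nu(\tau). \tag{5}$$

### Definition of the cochain

Let $PQ$ be short. Orient its dial and lift it to $\mathbb R$. Lift the window $W_p$, let $c_p$ be its centre, and let $\vartheta_p$ be the lifted angular coordinate of the direction of $p^*$ within it. Do the same for $q$, and set
$$F(p,q)=\frac16\int_{-3}^3\left(\left\lfloor\frac{c_p-c_q+t}d\right\rfloor+\frac12\right)dt-\frac{\vartheta_p-\vartheta_q}{2\pi}.$$
This is independent of the lifts. It changes sign if we exchange $p$ and $q$, or reverse the dial. As $y$ varies, $\lfloor x-y\rfloor-\lfloor x'-y\rfloor$ takes at most two consecutive values. Therefore
$$|F(p,q)-F(p',q)-F(p,q')+F(p',q')|\le1. \tag{6}$$

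Put $f(p,q)=\frac{1-\kappa}2F(p,q)$, with the dial oriented clockwise in $P$. Put $f(p,q)=0$ if $PQ$ is not short. The two planes induce opposite orientations on the dial, so $f$ is symmetric.

Let $\psi$ be the odd $d$-periodic function that equals $-1$ on $(0,5]$, equals $1$ on $[d-5,d)$, and is linear in between. Consider a triple $(p,q,r)$ with $PQ$ short. Measure the dial coordinate from the direction of $R$ towards the front, and put
$$\Psi_{PQ}=\frac1{12}\int_{W_p\cap W_q}\psi(t)\,dt.$$

Define an alternating cochain on the faces of the simplices of $z$ by
$$\begin{aligned}
\beta_1(p,p',p'')&=\omega_P(p,p',p''),\\
\beta_1(p,p',q)&=\omega_P(p,p',q)+f(p',q)-f(p,q),\\
\beta_1(p,q,r)&=\sum_{e\text{ short}}(1-\kappa_e)\Psi_e .
\end{aligned}$$
Set $\beta=\beta_1+\frac23\beta_0$. Then $\delta\beta=0$ on type 31, and $|\delta\beta|\le1$ on type 22 by (6). By (1), $\delta\beta(z)=\frac53\chi$. Since $t_{31}\ge2\chi$,
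$$\|z\|-\tfrac{11}6\|\partial M\|\ \ge\sum_{\sigma\text{ of type 211 or 1111}}z_\sigma\,\bigl(1-\delta\beta(\sigma)\bigr). \tag{7}$$

### Type 211

A *mark* is an oriented simplex $(p,p',q,r)$ whose planes span a face of $\widetilde T$, with $p^*$ in front and $p'^*$ behind.

**Lemma 5.** *We have $\delta\beta\le1$ on type 211. Over a face of $\widetilde T$, we have $\delta\beta\le0.95$ unless the simplex is a mark. For a mark,*
$$1-\delta\beta\ge\sum\frac{1+\kappa_v}{4\pi}\,\alpha .$$
*This sum has four terms, one for each end $v$ of the arc in $P$ and each of the labels $p,p'$. Here $\alpha$ is the angle at $v$ between the arc and the direction of the starred label.*

*Proof.* Expanding the coboundary gives $\delta\beta(p,p',q,r)=\Phi(p')-\Phi(p)$, where, up to a constant independent of $p$,
$$\Phi(p)=\beta_1(p,q,r)-\omega_P(p,q,r)+f(p,r)-f(p,q).$$
For a short edge, the corresponding signed $f$-term equals $\frac{1-\kappa}2F$ with the dial oriented towards the front.

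Consider one such edge, say $PQ$, with coordinates measured from the direction of $R$. Lift $W_p$ to $[x,x+3]$ with $|\vartheta_p|<\pi$. Let $h(y)$ be the integral from $0$ to $y$ of the periodic indicator function of $W_q$. Differentiating in $x$ shows that the integral term of $F$ is $\frac16(h(x)+h(x+3))$ plus a constant. So, up to a constant,
$$\tfrac12F+\Psi=\Theta-\frac{\vartheta_p}{4\pi},\qquad \Theta=\frac1{12}\Bigl(h(x)+h(x+3)+\int_x^{x+3}\psi\,dh\Bigr).$$
We normalize $\Phi=-\omega_P+\sum(1-\kappa)(\Theta-\vartheta_p/4\pi)$, summing over the short edges among $PQ$ and $PR$.

Suppose that $p^*$ is in front. If $0\in[x,x+3]$, then $\Theta=0$. Otherwise $0<x<d-3$, and
$$0\le\tfrac16h(x)\le\Theta\le\tfrac16h(x+3)\le\tfrac12,$$
with $\Theta=h(x)/6\le x/6$ when $x\le2$.

Let $v,w$ be the two feet, and let $\alpha_v,\alpha_w,\alpha_p$ be the angles of the triangle $vwp^*$. Then
$$\Phi(p)+\frac12=\frac{\alpha_v+\alpha_w+\alpha_p}{2\pi}+\sum_{\text{short}}(1-\kappa)\Bigl(\Theta-\frac\alpha{4\pi}\Bigr)\ \ge\ \sum_{\text{short}}\frac{1+\kappa}{4\pi}\alpha.$$

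If at most one of the two edges is short, then $\Phi(p)+\frac12\le1$. If both are short, Lemma 1(a) gives $x\le1+o(1)$ for one of them. In that case
$$\Phi(p)+\tfrac12\le\tfrac14+\tfrac{\alpha_p}{2\pi}+\tfrac12+\tfrac16+o(1)<0.95 .$$
If $p^*$ is behind, the same estimates hold for $\frac12-\Phi(p)$. All three claims follow. ∎

### Type 1111

Call a simplex *standard* if it is positive and spans a tetrahedron of $\widetilde T$. Each of its twelve corners has a value $g_p(v,\tau)$. Write $g_e,g_e'$ for the values at the two ends of the edge $e$.

**Lemma 6.** *A nonstandard simplex of type 1111 has $\delta\beta\le0.97$. A standard one satisfies*
$$1-\delta\beta\ge\frac{2S}{3\pi}+\frac16\Bigl(4-\sum_e(g_e+g'_e)\Bigr)-\sum_e\frac{\kappa_e}6(1-g_e-g'_e). \tag{8}$$

*Proof.* Take a positive simplex. At a short edge $e$, with windows $W$ and $W'$, it occupies an interval $[0,x_e]$ of the dial, where $x_e=(1+o(1))\theta_e/\ell_e$. The two terms $\Psi_e$ in its coboundary add up to
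$$\frac1{12}\int_{W\cap W'}\bigl(\psi(t)-\psi(t-x_e)\bigr)\,dt=:-J_e.$$
Apart from a jump of $-2$ at $0$, the function $\psi$ has slope between $0$ and $2/(d-10)$. Hence
$$J_e=\tfrac16\,\bigl|W\cap W'\cap[0,x_e]\bigr|-\rho_e,\qquad0\le\rho_e\le(1+o(1))\frac{\theta_e}{4\pi}.$$
By (2),
$$\delta\beta=\frac43-\frac{2S}{3\pi}-\sum_{e\text{ short}}(1-\kappa_e)J_e .$$

Suppose that the simplex is standard, so that $x_e=1$. If $\rho_e=0$, then $J_e\ge\frac16(1-g_e-g'_e)$ by inclusion–exclusion. If $\rho_e>0$, both windows miss the cell, so $g_e=g_e'=1$ and the same inequality holds. This proves (8). Also $\delta\beta\ge\frac13-o(1)$, so the oppositely oriented simplex has $\delta\beta<0$.

Now suppose that the planes do not span a tetrahedron of $\widetilde T$. It suffices to show that $|\delta\beta|\le0.97$.

Lemmas 3 and 1(c) give $S\ge\pi/2+0.18$. If $S\le0.9\pi$, all lengths are bounded by Lemma 1(c). The angles at short edges are then $o(1)$ by Lemma 1(b), so $\delta\beta\le1-0.12/\pi+o(1)<0.97$. If $S\ge0.9\pi$, then $\delta\beta\le\frac43-\frac{5S}{12\pi}+o(1)<0.97$.

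For the lower bound we claim that $\sum\min(3,x_e)\le5+o(1)$. There are at most five short edges. Let $x=x_e$ be the largest value. If $x\le1$, the claim is clear. If the edge opposite $e$ is short, Lemma 1(b) gives $x\le1+o(1)$, which suffices. In the remaining case, Lemma 1(a) bounds the sum by $\min(3,x)+4/x+o(1)\le5+o(1)$. Therefore $\delta\beta\ge-\frac56-o(1)$. ∎

## 7. Summing the estimates

For a triangle $\tau\subset P$, let $a_p(\tau)$ be the total coefficient of the standard simplices having label $p$ at $\tau$. For an arc $\gamma\subset P$, let $m_p(\gamma)$ be the total coefficient of the marks at $\gamma$ containing $p$.

Let $V$ be the total coefficient of the *exceptional* simplices. These are the nonstandard simplices of type 1111, and the simplices of type 211 over faces of $\widetilde T$ that are not marks.

Let $\gamma$ separate $\tau$ from $\tau'$, with $\tau$ on the side of $p^*$. Sum the vanishing coefficients of $(p,q,r)$ in $\partial z$ over all $q,r$ in the other two planes of the face at $\gamma$. Marks that change $q$ or $r$ cancel, leaving
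$$a_p(\tau)-a_p(\tau')=m_p(\gamma)+\varepsilon_p(\gamma),\qquad\sum_{p,\gamma}|\varepsilon_p(\gamma)|\le12V. \tag{9}$$

Next put $a(\tau)=\sum_pa_p(\tau)$. In the definition of $\beta_0$ we may weight area by any bounded invariant function $\rho$. Then $2\pi\,\delta\beta_0(z)=\int_{\partial M}\rho$. Take $\rho=\operatorname{sign}(a(\tau)-1)$ on each $\tau$. Each $\tau$ has area $\pi-o(1)$, and any simplex has truncation area at most $4\pi$. So
$$\sum_\tau|a(\tau)-1|\le5V. \tag{10}$$

Fix a label $p$ and a vertex $v$ of its plane. For an arc $\gamma$ at $v$, let $\alpha(\gamma)<\pi$ be its angle with the direction of $p^*$, and let $\nu[\gamma]$ be the $\nu$-mass inside that angle. Define
$$u=\sum_\tau\nu(\tau)a_p(\tau),\qquad \mu=\sum_{\gamma\ni v}\nu[\gamma]\,m_p(\gamma),\qquad\varepsilon=\sum_{\gamma\ni v}|\varepsilon_p(\gamma)|,$$
$$\mu'=\sum_\tau\nu(\tau)\,m_p(\tau\cap\tau^+),\qquad\mu''=\sum_{\text{bridges }\tau\ni v}g_p(v,\tau)\,|a_p(\tau)-u|.$$
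We write $u_p(v)$ for $u$ when needed. These quantities satisfy three relations.

First, let $\tau_0$ contain the direction opposite to $p^*$. By (9), $|u-\mu-a_p(\tau_0)|\le\varepsilon$, and $a_p(\tau)\ge a_p(\tau_0)-\varepsilon$ for every $\tau\ni v$. So
$$a_p(\tau)\ge u-\mu-2\varepsilon\qquad(\tau\ni v). \tag{11}$$

Second, let $\theta(\tau)$ be the angle of $\tau$ at $v$. The probability measures $\theta/2\pi$ and $\nu$ satisfy $\alpha(\gamma)/2\pi-\nu[\gamma]=o(1)$. Summation by parts around $v$, using (9), gives
$$\sum_{\gamma\ni v}\frac{\alpha(\gamma)}{2\pi}m_p(\gamma)=\sum_{\tau\ni v}\frac{\theta(\tau)}{2\pi}a_p(\tau)-u+\mu+o(1)\varepsilon. \tag{12}$$

Third, suppose that $v$ is low. The numbers $g_p(v,\tau)$ sum to $d-3$. They equal 1 on the fan triangles, where $a_p$ has mean $u$, and vanish elsewhere except on two bridges. By (11),
$$\sum_{\tau\ni v}g_p(v,\tau)a_p(\tau)\ge(d-3)u+\mu''-4\mu-8\varepsilon. \tag{13}$$

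**Proposition 7.** *Every fundamental cycle satisfies*
$$\|z\|\ge\tfrac{11}6\|\partial M\|+\tfrac53e_L+\tfrac73e_H+\frac V{50}+\sum_{p,\ v\text{ low}}\frac{\kappa_v}6(\mu+\mu'+\mu'')-\frac23\sum_{p,\ v\text{ high}}u .$$

*Proof.* Apply Lemmas 5 and 6 to (7). The exceptional simplices contribute at least $0.03V$. We distribute the contributions of marks and standard simplices among the vertices $v$ of $\partial M$. Let a bar denote summation over $p$ at a fixed $v$. Up to a total error $o(1)V$, we have the following lower bounds.

| Source | Contribution at $v$ | By |
|---|---|---|
| marks | $\frac{1+\kappa}2(1-\bar u+\bar\mu)$ | (10), (12) |
| first term of (8) | $\frac23$ | (10) |
| second term of (8) | $-\frac16(\bar u-\bar\mu')$ | (5), (9) |
| third term of (8) | $-\frac{\kappa d}{12}+\frac\kappa6\bigl((d-3)\bar u+\bar\mu''-4\bar\mu\bigr)$ | (10), (13) |

The error is $o(1)V$ because each error from (9) or (10) is multiplied by a cell angle, a value of $\nu$, a value of $\kappa$, or the factor $o(1)$ in (12).

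At a high vertex the total is at least $\frac76-\frac23\bar u$.

At a low vertex we have $\kappa(d-6)=4$. So the constant term is $\frac76-\frac{\kappa(d-6)}{12}=\frac56$, and the coefficient of $\bar u$ is $-\frac23+\frac{\kappa(d-6)}6=0$. Each of $\bar\mu,\bar\mu',\bar\mu''$ has coefficient at least $\kappa/6$.

Each edge has two ends, and the proposition follows. ∎

Declaring every edge low gives the lower bounds of Theorem B, whose proof is now complete.

## 8. Proof of Theorem A

Let $M$ cover $O_{N,k}$, with its given low and high edges. Put
$$E=V+\sum_{p,\ v\text{ low}}(\mu+\mu'+\mu'').$$
We will show that
$$\sum_{p,\ v\text{ high}}u_p(v)\le\frac{C_N}{k-85}\,E, \tag{14}$$
where $C_N$ denotes a constant depending only on $N$. For large $k$, the negative term in Proposition 7 is then absorbed by the two terms before it. Together with (4), this proves Theorem A.

For two families of numbers, write $x\approx y$ if $\sum|x-y|\le C_NE$. The sum runs over all labels, vertices and triangles indexing the families, modulo $\Gamma$.

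**Step 1: propagation between low vertices.** Let $v$ be low. On its fan triangles, $a_p$ has mean $u_p(v)$ and satisfies (11). So $a_p(\tau)\approx u_p(v)$ on them. By (9) and the definition of $\mu'$, also $a_p(\tau^+)\approx u_p(v)$. By the definition of $\mu''$, we have $a_p(\tau)\approx u_p(v)$ for every bridge $\tau\ni v$ with $g_p(v,\tau)\ge1/N$.

Each child $w$ of $v$ has $g_p(w,\tau^+)\ge1/N$ for some fan triangle $\tau$ of $v$. Hence $u_p(w)\approx u_p(v)$ whenever $w$ is a low child of a low vertex $v$.

**Step 2: $a_p$ is small on strips.** Let $C$ be a lift of one of the triangles $C_j$. Its three vertices are core vertices, so they are low. Parent–child arcs connect them, so their values of $u_p$ agree up to $\approx$. Moreover, $C$ is either a fan triangle of one of them, or a bridge with $g_p\ge\frac12$ at one of them. By Step 1,
$$a_p(C)\approx u_p(v)\qquad(v\in C).$$

Now let $\tau$ be any triangle at a core vertex $v$, and choose such a triangle $C\ni v$. Then
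$$\sum_p\bigl(a_p(\tau)-u_p(v)\bigr)=a(\tau)-a(C)+\sum_p\bigl(a_p(C)-u_p(v)\bigr)\approx0$$
by (10). The negative parts of the summands on the left are controlled by (11). Therefore $a_p(\tau)\approx u_p(v)$.

Every triangle of a strip $D$ contains a core vertex, and consecutive core vertices share a triangle $C$. Also, $a_p$ has finite support, while $D$ is infinite. Summing these differences along $D$ gives
$$\sum_{p,D}\ \max_{\tau\subset D}a_p(\tau)\le C_NE. \tag{15}$$

**Step 3: high vertices.** Let $v$ be high, and let $\tau$ be a fan triangle of $v$ with $\nu(\tau)>0$. Walk from $\tau$ around $v$, crossing each arc towards the side of $p^*$. By Lemma 4, within 27 steps we reach a sector of some strip $D$. By (9), $a_p(\tau)$ is at most $\max_Da_p$ plus the errors $|\varepsilon_p(\gamma)|$ along the walk.

The measure $\nu$ omits 40 triangles at each end of the fan. So the whole sector is at least ten cells away from the direction of $p^*$.

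For given $p$ and $D$, at most one boundary vertex of $D$ has this property. Indeed, suppose that $v$ and $w$ both do. The segment $vw$ lies in the convex set $D$. So the angles of the triangle $vwp^*$ at $v$ and $w$ exceed the lengths of the respective short edges. This contradicts Lemma 1(a).

Thus each pair $(p,D)$, and each pair $(p,\gamma)$, is used by a bounded number of walks. By (15) and (9),
$$\sum_{p,\ v\text{ high}}\ \sum_{\nu(\tau)>0}a_p(\tau)\le C_NE .$$
At a high vertex, $\nu(\tau)\le1/(k-85)$. This proves (14), and with it Theorem A. ∎

## 9. A remark on the conjecture of Frigerio and Moraschini

It is proved in [FM1], for small $\ell$, that the regular tetrahedron $\Delta_\ell$ maximizes volume among truncated tetrahedra with all edge lengths at least $\ell$. The same statement is conjectured there for all $\ell$. It fails for large $\ell$.

Assign an angle $\theta<\pi/3$ to the three edges at one vertex, and the angle $(\pi-\theta)/2-\epsilon$ to the other three. As $\epsilon\to0$, three vertices become ideal, so all six lengths tend to infinity. The limit is half of an ideal triangular prism. In terms of the Lobachevsky function $\Lambda$, its volume is
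$$\tfrac12\Bigl(3\Lambda(\theta)+3\Lambda\bigl(\tfrac{\pi-\theta}2\bigr)+\Lambda\bigl(\tfrac{\pi-3\theta}2\bigr)\Bigr).$$
This equals $v_3$ at $\theta=\pi/3$, where its left derivative is $-\infty$. For slightly smaller $\theta$, it therefore exceeds $v_3=\lim_{\ell\to\infty}\operatorname{vol}\Delta_\ell$.
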